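\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\z}{\zeta}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GLbar}{\overline{\operatorname{GL}}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\diag}{\operatorname{diag}}
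\renewcommand{\setminus}{\smallsetminus}
\newcommand{\Part}[1]{\par\smallskip\noindent\textup{(#1)}\enspace}
\newcommand{\Step}[1]{\par\medskip\noindent\textbf{\boldmath #1.}\enspace}

\begin{document}

\title[Self-maps of moduli spaces of hypersurfaces]
{Holomorphic self-maps of the moduli space of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and $d\ge3$ with $(n,d)\ne(2,3)$, and let $\mathcal M_d^n$ be
the moduli orbifold of smooth complex hypersurfaces of degree $d$ in
$\mathbb P^n$. We prove that the identity is the only nonconstant
holomorphic map $\mathcal M_d^n\to\mathcal M_d^n$. In particular
$\mathcal M_d^n$ has no nontrivial automorphisms, which was known for cubic
surfaces. We also prove that the coarse moduli space has no nontrivial
biholomorphic automorphisms unless $(n,d)=(3,3)$, and that every holomorphic
map from $\mathcal M_d^n$ to a moduli orbifold of hypersurfaces of smaller
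dimension is constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $n\ge1$ and $d\ge3$. Let $W$ be the space of complex forms of
degree $d$ in $x_0,\dots,x_n$, let $U\subset W$ be the set of forms $f$ that
define a smooth hypersurface $X_f\subset\PP^n$, and let $\D=W\setminus U$ be
the discriminant. The connected group
\[
  \GLbar:=\GL_{n+1}(\CC)/\mu_d
\]
acts on $U$ by substitution. The stabilizer of $f$ is the finite group
$\Lin(X_f)\subset\PGL_{n+1}(\CC)$ of linear automorphisms of $X_f$. The
quotient
\[
  \Mcal_d^n:=[U/\GLbar]
\]
is the moduli orbifold of smooth hypersurfaces, and we write $M_d^n$ for its
coarse space.

The orbifold $\Mcal_d^n$ has a finite \'etale cover by a smooth
variety~\cite[Theorem~1.2]{JL}; for $n=1$ one can take the moduli space
$M_{0,d}$ of $d$ ordered points on $\PP^1$. Hence $\Mcal_d^n=[\Tcal/\G]$,
where $\Tcal$ is a simply connected complex manifold and $\G$ is the orbifold
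fundamental group.

\begin{definition}
A \emph{holomorphic map} $[\Tcal/\G]\to[\Tcal'/\G']$ is a pair $(\Phi,\rho)$
consisting of a homomorphism $\rho:\G\to\G'$ and a $\rho$-equivariant
holomorphic map $\Phi:\Tcal\to\Tcal'$. For $\g\in\G'$, the pairs
$(\Phi,\rho)$ and $(\g\Phi,\g\rho\g^{-1})$ are regarded as the same map. The
map is \emph{constant} if $\Phi$ is constant.
\end{definition}

A holomorphic map between two of these orbifolds is thus a rule that turns
holomorphic families of smooth hypersurfaces into other such families,
compatibly with isomorphisms and base change. Royden's theorem~\cite{Royden}
implies that the moduli orbifold of curves of genus at least $3$ has no
nontrivial automorphisms. Baldi, Farb, Javanpeykar and Stover~\cite{BFJS}
recently proved the same for cubic surfaces. We prove it in all dimensions and
degrees, and we do not assume that the map is invertible.

We call $(n,d)$ \emph{admissible} if $n\ge2$, $d\ge3$ and $(n,d)\ne(2,3)$.

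\begin{theorem}\label{thm:self}
Let $(n,d)$ be admissible. Every nonconstant holomorphic map
$\Mcal_d^n\to\Mcal_d^n$ is the identity.
\end{theorem}

\begin{theorem}\label{thm:down}
Let $(n,d)$ be admissible, let $1\le n'\le n$, and let $d'\ge3$. If there is
a nonconstant holomorphic map $\Mcal_d^n\to\Mcal_{d'}^{n'}$, then $n'=n$ and
$d$ divides $d'$.
\end{theorem}

So the only nonconstant holomorphic way to turn a smooth hypersurface into one
of no larger dimension and no larger degree is to leave it alone. For
automorphisms we can also forget the orbifold structure.

\begin{corollary}\label{cor:coarse}
Let $(n,d)$ be admissible with $(n,d)\ne(3,3)$. Then every biholomorphic
automorphism of the variety $M_d^n$ is the identity.
\end{corollary}

\begin{remark}
Both exceptions in Corollary~\ref{cor:coarse} are needed. The space $M_3^2$ is
the $j$-line. The space $M_3^3$ is the complement in $\PP(1,2,3,4,5)$ of a
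divisor of weight $4$ whose equation involves the coordinate of weight
$4$~\cite[\S9.4]{Dolgachev}. It is therefore a quotient $\CC^4/\mu_4$, on
which a torus acts nontrivially.
\end{remark}

The proof is built around the Fermat hypersurface and its large automorphism
group $G$. It has the following steps.
\begin{itemize}
\item A homomorphism out of $\G$ that is not injective on $G$ has finite
image. So a nonconstant map is injective on $G$.
\item Only the Fermat hypersurface can carry a copy of $G$. So a nonconstant
self-map fixes the Fermat point, and some iterate commutes with $G$. The
derivative of this iterate is diagonal in the basis of monomials.
\item Such a map preserves the fixed locus of each subgroup of $G$. Some of
these loci are moduli spaces of points on a line or of plane cubics, where
self-maps are understood. This determines a few eigenvalues of the derivative.
\item Along the locus of forms $g(x_0,x_1)+x_2^d+\dots+x_n^d$, the derivative
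in the normal directions is a matrix-valued covariant of the binary form $g$.
The Schwarz lemma shows that it has no pole along the discriminant, so it is a
scalar. This determines the remaining eigenvalues.
\item Cartan's uniqueness theorem finishes the proof.
\end{itemize}

\section{Background}

For curves, Antonakoudis, Aramayona and Souto~\cite{AAS} extended Royden's
theorem to non-invertible maps between moduli spaces. In genus zero the theory
goes back to Kaliman~\cite{Kaliman} and Lin~\cite{Lin}, and it has been
developed further in~\cite{ChenSalter,DHMS}. These results cover binary forms,
and we use them in Section~\ref{sec:fixed}. Farb~\cite{Farb} has proposed as a
guiding principle that every nonconstant holomorphic map between natural
moduli spaces comes from a geometric construction. Theorem~\ref{thm:self}
confirms this for self-maps of $\Mcal_d^n$.

The closest earlier result is the theorem of~\cite{BFJS} that $\Mcal_3^3$ has
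no nontrivial automorphisms. Its proof uses the description of $\Mcal_3^3$ as
a divisor complement in a ball quotient~\cite{ACT}. That paper also records an
alternative argument of McMullen based on surfaces with an Eckardt involution.
Its authors report that their method applies to certain divisor complements of
type~IV, and they ask about automorphisms and morphisms of other divisor
complements in locally symmetric varieties, mentioning plane quartics. Our
argument needs no such uniformization. As far as we know,
Theorem~\ref{thm:self} is new for every admissible pair, including
non-invertible maps in the case $(3,3)$. A different rigidity question, about
deformations of period maps of hypersurfaces, is studied in~\cite{DSS}.

Several of our tools come from elsewhere. The study of a fixed locus modulo a
normalizer goes back to Luna~\cite{Luna}; see~\cite{MS} for its use together
with the sorting of monomials by characters. The use of cyclic covers to
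obtain better period maps is taken from~\cite{CT,ACT}.
Proposition~\ref{prop:kill} is an analogue of the normal generation theorems
of Lanier and Margalit~\cite{LM} for mapping class groups, and the last step
of its proof is a degeneration argument in the style of Zariski.

\section{Limits of the Results and Open Questions}

Our proofs use the full orbifold and the complex numbers. They leave the
following questions open.
\begin{enumerate}
\item Can the case $n'=n$, $d'>d$ of Theorem~\ref{thm:down} occur? For $n'>n$
the construction $f\mapsto f+x_{n+1}^d$ gives a nonconstant map from a
$\mu_d$-gerbe over $\Mcal_d^n$ to $\Mcal_d^{n+1}$. Is it the only one?
\item Theorem~\ref{thm:self} shows that $\G$ is its own normalizer in the
group of biholomorphisms of $\Tcal$. Is it the whole group?
\item What happens in positive characteristic, where Frobenius gives further
self-maps?
\end{enumerate}

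\section{The Fermat Hypersurface and Its Automorphisms}\label{sec:fermat}

From now on $(n,d)$ is admissible unless we say otherwise.

Let $\hat U\to U$ be the Galois covering with group $\G$ obtained by pulling
back $\Tcal\to\Mcal_d^n$. The group $\GLbar$ acts on $\hat U$, commuting with
$\G$, and $\hat U\to\Tcal$ is a principal $\GLbar$-bundle. In particular
$\hat U$ is connected. A point of $\hat U$ lying over $f\in U$ and $p\in\Tcal$
gives identifications
\[
  \G_p=\Lin(X_f),\qquad T_p\Tcal=R(f)_d,
\]
where $R(f)=\CC[x_0,\dots,x_n]/(\partial_0f,\dots,\partial_nf)$ is the
Jacobian ring.

Let $F=x_0^d+\dots+x_n^d$. Fix a point $\hat F\in\hat U$ over $F$, with image
$o\in\Tcal$. A linear automorphism of $X_F$ permutes the components of the
Hessian, so
\[
  G:=\G_o=A\rtimes S_{n+1},\qquad A:=\mu_d^{n+1}/\mu_d\cong(\ZZ/d\ZZ)^n .
\]
The group $A$ is generated by the substitutions $r_i$ that multiply $x_i$ by
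$\z_d=e^{2\pi\sqrt{-1}/d}$ and fix the other variables. The tangent space
$T:=T_o\Tcal$ has as a basis the monomials $x^a$ with $a$ in
\[
  I:=\bigl\{(a_0,\dots,a_n):\ a_0+\dots+a_n=d,\ \ 0\le a_i\le d-2\bigr\}.
\]
The group $A$ acts on these monomials through pairwise distinct characters.

\begin{lemma}\label{lem:group}
\Part{a} Every nontrivial normal subgroup of $G$ contains
$\diag(\z,\z^{-1},1,\dots,1)$ for some $\z\in\mu_d$ with $\z\ne1$. The group
$G$ acts faithfully on $T$.
\Part{b} Let $Y\subset\PP^{n'}$ be a smooth hypersurface of degree $d'\ge3$
with $1\le n'\le n$, and let $\iota:G\to\Lin(Y)$ be an injective homomorphism.
Then $n'=n$ and $d\mid d'$. If $d'=d$, then in suitable coordinates $Y=X_F$
and $\iota(A)=A$.
\Part{c} Let $\alpha$ be an automorphism of $G$ with $\alpha(A)=A$. Suppose
that some $L\in\GL(T)$ satisfies $L\g=\alpha(\g)L$ for all $\g\in G$. Then
$\alpha$ is inner.
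\end{lemma}

\begin{proof}
(a) The commutator of an element outside $A$ with a suitable $r_i$ is
$r_jr_i^{-1}\ne1$. So the subgroup contains a nontrivial element of $A$. Its
commutator with a suitable transposition is conjugate to an element of the
stated form. Such an element moves $x_0x_2x_3^{d-2}$ if $n\ge3$, and it moves
$x_0^2x_1x_2^{d-3}$ if $d\ge4$. Hence the kernel of the action on $T$ is
trivial.

\Part{b} Lift $\iota(r_i)$ to a matrix $R_i\in\GL_{n'+1}(\CC)$ of finite
order. The commutator of $R_i$ and $R_j$ is a scalar. Conjugating by a lift of
$\iota((i\,j))$ shows that this scalar equals its inverse, so it is $\pm1$.
Hence each $R_i^2$ commutes with every $R_j$.

Let $s$ be the number of joint eigenspaces of $R_0^2,\dots,R_n^2$. The group
of squares in $A$ embeds in a torus of dimension $s-1$, so it is generated by
$s-1$ elements. Since $d\ge3$, it needs $n$ generators. Thus
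$n+1\le s\le n'+1$. It follows that $n'=n$ and that the eigenspaces are lines.
The $R_j$ preserve these lines, so in suitable coordinates $\iota(A)$ is
diagonal. By counting, it is the whole $d$-torsion subgroup $A$ of the
diagonal torus.

The equation of $Y$ is then a semi-invariant of $\mu_d^{n+1}$, so it is a
monomial times a polynomial in $x_0^d,\dots,x_n^d$. The monomial is $1$
because $Y$ is irreducible. Hence $d\mid d'$. If $d'=d$, the equation is
$\sum c_ix_i^d$ with all $c_i\ne0$, and we rescale the coordinates.

\Part{c} The automorphism of $S_{n+1}=G/A$ induced by $\alpha$ is inner. This
needs an argument only for $S_6$. There the commutator group $[\sigma,A]$ is
cyclic when $\sigma$ is a transposition, but not when $\sigma$ is a product of
three disjoint transpositions. So we may assume that $\alpha$ induces the
identity on $S_{n+1}$.

The elements of $A$ that commute with the stabilizer of $i$ in $S_{n+1}$ are
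the powers of $r_i$. Hence $\alpha(r_i)=r_i^k$, with $k$ prime to $d$ and
independent of $i$. The monomials $x_0x_1x_2^{d-2}$ and $x_0^jx_1^{d-j}$ show
that the eigenvalues of $r_0$ on $T$ other than $1$ form the set
$\mu_d\setminus\{1,\z_d^{-1}\}$. The operators $r_0$ and $r_0^k$ are conjugate
by $L$, so $k\equiv1\pmod d$. Thus $\alpha$ is the identity on $A$, and $L$ is
diagonal in the basis of monomials.

Write $\alpha((0\,1))=\eta\cdot(0\,1)$ with
$\eta=\diag(\eta_0,\dots,\eta_n)\in A$. Since $L$ is diagonal and invertible,
$\eta$ fixes every basis monomial that is fixed by $(0\,1)$. These include the
products of $x_0x_1$ with all monomials of degree $d-2$ in $x_2,\dots,x_n$.
Hence $\eta_2=\dots=\eta_n$, which we may take to be $1$, and then
$\eta_0\eta_1=1$. In the same way, for each $i$ there is a $t_i\in\mu_d$ such
that $\alpha((i-1\;\,i))$ sends $x_{i-1}$ to $t_ix_i$, sends $x_i$ to
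$t_i^{-1}x_{i-1}$, and fixes the other variables. Conjugation by one element
of $A$ makes all the $t_i$ equal to $1$.
\end{proof}

\section{The Hodge Metric and Its Growth near Binary Discriminants}
\label{sec:hodge}

Through Proposition~\ref{prop:hodge} we allow any $n\ge1$ and $d\ge3$. Fix a
multiple $N=\ell d$ of $d$ with $N\ge n+1$. For $f\in U$ put
\[
  f^+=f+x_{n+1}^d+\dots+x_{N-1}^d,\qquad Y_f=\{f^+=0\}\subset\PP^{N-1}.
\]
Let $\Omega$ be the contraction of $dx_0\wedge\dots\wedge dx_{N-1}$ with the
Euler field. For a form $P$ of degree $kd$ let
\[
  \omega_P=\operatorname{Res}\frac{P\,\Omega}{(f^+)^{\ell+k}}
  \in H^{N-2}_{\mathrm{prim}}(Y_f,\CC).
\]
Let $\Fcal^\bullet$ be the Hodge filtration and put $q=N-1-\ell$. By
Griffiths~\cite{Griffiths}, the class $\omega_1$ spans the smallest nonzero
step $\Fcal^q$, and $P\mapsto\omega_P$ induces an isomorphism
$R(f^+)_d\cong\Fcal^{q-1}/\Fcal^q$. The Gauss--Manin derivative of $\omega_1$
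in the direction $v\in W$ is $-\ell\omega_v$.

This polarized variation of Hodge structure on $U$ is equivariant for
$\GL_{n+1}(\CC)$, so its period map is locally constant along orbits. Since
$\Tcal$ is simply connected, $\pi_1(\hat U)$ is generated by loops in an
orbit. The monodromy of such a loop is induced by a scalar in
$\mu_d\subset\GL_{n+1}(\CC)$. This scalar is an automorphism of every $Y_f$,
so it preserves the Hodge filtration everywhere. We therefore get a
single-valued horizontal period map from $\Tcal$ to the period domain. It is
an immersion, because $R(f)_d$ injects into $R(f^+)_d$. Pulling back the Hodge
metric gives a $\G$-invariant Hermitian metric $\|\cdot\|$ on $\Tcal$.

\begin{proposition}\label{prop:hodge}
\Part{a} There is a constant $C$ such that $\|\delta'(0)\|\le C/r$ for every
holomorphic map $\delta:\{|t|<r\}\to\Tcal$.
\Part{b} A holomorphic map $\Tcal\to\Tcal$ that fixes a point and has
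derivative the identity there is the identity.
\Part{c} A holomorphic map $(\Phi,\rho):\Mcal_d^n\to\Mcal_{d'}^{n'}$ with
$\rho(\G)$ finite is constant.
\end{proposition}

\begin{proof}
(a) The holomorphic sectional curvature of a period domain in horizontal
directions is bounded above by a negative constant~\cite[Theorem~9.1]{GS}.
Apply the Ahlfors--Schwarz lemma.
\Part{b} By (a), $\Tcal$ is Kobayashi hyperbolic. The assertion is Cartan's
uniqueness theorem for hyperbolic manifolds~\cite[Chapter~V, \S3]{Kobayashi}.
\Part{c} The manifold $\hat U/\ker\rho$ is a finite cover of $U$, so it is
quasi-projective. Composing $\Phi$ with the period map of the target gives a
polarized variation of Hodge structure on it with trivial monodromy. This
variation is constant by the theorem of the fixed
part~\cite[Theorem~7.22]{Schmid}. The period map is an immersion, so $\Phi$ is
constant.
\end{proof}

Now let $n\ge2$ and $d\ge4$. Write $(x,y)=(x_0,x_1)$ and
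$z=(x_2,\dots,x_n)$. Let $V_j$ be the space of forms of degree $j$ in $x,y$,
with a fixed norm $|\cdot|$, and let $V_d^\circ\subset V_d$ be the set where
$\Disc\ne0$. For $g\in V_d^\circ$ put
\[
  f_g=g(x,y)+x_2^d+\dots+x_n^d .
\]
These forms are fixed by
\[
  H:=\langle r_2,\dots,r_n\rangle\subset A .
\]
The tangent space at $f_g$ is the direct sum of the spaces
$R(g)_{d-|b|}\,z^b$ with $0\le b_i\le d-2$, and $H$ acts on the summands
through distinct characters. For $j\le d-2$ we have $R(g)_j=V_j$.

\begin{proposition}\label{prop:growth}
Fix $2\le j\le d-2$ and a monomial $z^b$ of degree $d-j$.
\Part{a} For $g$ in a bounded subset of $V_d$ there is a $c>0$ such that
$f_g+thz^b$ is smooth whenever $h\in V_j$, $|h|\le1$ and
$|t|<c\,|\Disc g|^{j/d}$.
\Part{b} Suppose that $g_0\in V_d$ has one double root and $d-2$ simple roots,
and that $g_0(1,0)\ne0$. Let $\e\mapsto g_\e$ be a holomorphic disc that meets
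$\{\Disc=0\}$ transversally at $g_0$. Then there are $c>0$ and $k$ such that,
for all small $\e\ne0$ and all $h\in V_j$, the tangent vector $hz^b$ at
$f_{g_\e}$ satisfies
\[
  \|hz^b\|\ge c\,\bigl(\log(1/|\e|)\bigr)^{-k}\,|h| .
\]
\end{proposition}

\begin{proof}
(a) Let $(x,y,z)\ne0$ be a common zero of the partial derivatives. If $x=y=0$,
then $z=0$. So we may assume that $\max(|x|,|y|)=1$. Let
$R=\max_{i\ge2}|x_i|$. The equations $d\,x_i^d=-b_i\,t\,hz^b$ for $i\ge2$ give
$R^d\le C|t|R^{d-j}$, and so $R\le C|t|^{1/j}$. The equations
$g_x=-th_xz^b$ and $g_y=-th_yz^b$ then give
\[
  |g_x|+|g_y|\le C|t|^{d/j}.
\]
The forms $\Disc(g)x^{2d-3}$ and $\Disc(g)y^{2d-3}$ are combinations of $g_x$
and $g_y$ with coefficients that are polynomial in $g,x,y$. Hence
$|\Disc g|\le C|t|^{d/j}$, which proves (a).

\Part{b} We write $a\preceq b$ if $a\le C(\log(1/|\e|))^k\,b$ with $C$ and $k$
independent of $\e$ and $h$. We write $a\approx b$ if $a\preceq b$ and
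$b\preceq a$. It suffices to work on a slit disc, and we abbreviate $g_\e$ to
$g$.

In a geometric variation of Hodge structure on the punctured disc, the Hodge
norm of a flat section on the slit disc is
$\preceq1$~\cite[Theorem~6.6]{Schmid}. Applying this to a flat frame and to
its dual shows that
\begin{equation}\label{eq:schmid}
  \text{Hodge norm of a class}\ \approx\
  \text{size of its coordinates in a flat frame.}
\end{equation}

Put $v=hz^b$. The classes $\omega_v$ and $\omega_1$ belong to different
characters of $H$, so they are orthogonal. Thus the Hodge norm of $\omega_v$
is the norm of its image in $\Fcal^{q-1}/\Fcal^q$. The Hodge metric dominates
a constant multiple of the operator norm of the derivative of the period map,
so
\begin{equation}\label{eq:wp}
  \|v\|\ge c\,\|\omega_v\|/\|\omega_1\| .
\end{equation}

We express the right side through periods of a curve. The complement of
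$Y_{f_g}$ is the quotient of the Milnor fibre $\{f_g^+=1\}$ by $\mu_d$. This
gives a flat embedding of $H^{N-2}_{\mathrm{prim}}(Y_{f_g})$ in the cohomology
of the Milnor fibre. Up to a nonzero constant, it sends $\omega_P$ to the
class of $P\,dx_0\cdots dx_{N-1}/df_g^+$.

Write $f_g^+=g+Q$ with $Q=x_2^d+\dots+x_{N-1}^d$. By the Sebastiani--Thom
theorem in the form given in~\cite{Oka}, the reduced homology of the Milnor
fibre is spanned by joins $\g*\delta$ of a $1$-cycle $\g$ in $\{g=1\}$ and a
reduced $(N-3)$-cycle $\delta$ in $\{Q=1\}$. The join consists of the points
$(t^{1/d}u,(1-t)^{1/d}w)$ with $u\in\g$, $w\in\delta$ and $0\le t\le1$, so it
is flat when $\g$ is flat. Put $\eta_h=h\,dx\,dy/dg$. Fubini's theorem gives
\begin{multline*}
  \int_{\g*\delta}\frac{hz^b\,dx_0\cdots dx_{N-1}}{df_g^+}\\
  =\pm B\Bigl(\frac{j+2}{d},\frac{|b|+N-2}{d}\Bigr)
   \int_\g\eta_h\int_\delta\frac{z^b\,dx_2\cdots dx_{N-1}}{dQ},
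\end{multline*}
where $B$ is the beta function. The same formula holds for $h=1$, $j=0$,
$b=0$. The last integral does not depend on $g$. It is nonzero for some
$\delta$, since $\omega_v\ne0$ for $h\ne0$ and $\omega_1\ne0$. Let $\Pi(h)$ be
the largest absolute value of a period of $\eta_h$ over a flat basis of
$H_1(\{g=1\})$. By~\eqref{eq:schmid},
\[
  \|\omega_v\|\approx\Pi(h),\qquad\|\omega_1\|\approx\Pi(1).
\]
In view of~\eqref{eq:wp}, it remains to prove that $\Pi(1)\preceq1$ and
$|h|\preceq\Pi(h)$.

The curve $\{g=1\}$ is the affine part of the smooth plane curve $w^d=g(x,y)$.
In terms of $s=x/y$ we have
\[
  \eta_h=\pm\frac1d\,\frac{h(s,1)\,ds}{g(s,1)^{(j+2)/d}} .
\]
If $0\le j\le d-3$, this form is holomorphic on the projective curve.
Applying~\eqref{eq:schmid} to the family of these curves gives
\[
  \Pi(h)^2\approx\int_\CC\frac{|h(s,1)|^2}{|g(s,1)|^{2(j+2)/d}}\,dA(s).
\]
The integral is at least $c|h|^2$, since $g(s,1)$ is uniformly bounded on
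$|s|\le1$. For $j=0$ and $h=1$ the exponent $4/d$ is at most $1$. Only two
roots of $g$ approach each other, and their distance is comparable to
$|\e|^{1/2}$. So the integral is $O(\log(1/|\e|))$, and $\Pi(1)\preceq1$.

Finally let $j=d-2$. Let $s_1,\dots,s_d$ be the roots of $g(s,1)$, which stay
bounded, and let $\kappa_i$ be the residue of $h(s,1)\,ds/g(s,1)$ at $s_i$.
The periods of $\eta_h$ around the punctures of $\{g=1\}$ are
$\pm2\pi\sqrt{-1}\,\kappa_i$. Since
$h(s,1)=\sum\kappa_i\,g(s,1)/(s-s_i)$, we get $|h|\le C\,\Pi(h)$.
\end{proof}

\section{Homomorphisms That Kill an Automorphism of the Fermat Hypersurface}

\begin{proposition}\label{prop:kill}
Let $\rho$ be a homomorphism from $\G$ to any group. If $\rho$ is not
injective on $G$, then $\rho(\G)$ is finite cyclic.
\end{proposition}

\begin{proof}
We also write $\rho$ for its composition with the surjection
$\pi_1(U)\to\G$. This surjection factors through $\pi_1(\PP U)$, where $\PP U$
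is the image of $U$ in $\PP W$.

We use the following consequence of versality~\cite[Chapter~II]{GLS}. Suppose
that $X_f$ has isolated singularities and that $W$ surjects onto the direct
sum of their Tjurina algebras. Then the germ of $W$ at $f$ is the product of
the bases of the miniversal deformations of the singularities and a smooth
factor, and $\D$ is the union of the pullbacks of their discriminants. The
hypothesis holds if $X_f$ has one cusp (a singularity of type $A_2$) or at
most $d$ nodes. We say that $\rho$ \emph{collapses} at such an $f$ if, for a
small ball $B$ about $f$, all meridians of $\D$ in $\pi_1(B\setminus\D)$ have
the same image under $\rho$.

Call $f$ \emph{binodal} if $X_f$ has two nodes and no other singular point,
and \emph{cuspidal} if it has one cusp and no other singular point. Each of
these two strata is connected, since it consists of the translates of a
Zariski open subset of a linear space. Along each of them the pair $(W,\D)$ is
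locally a product. So if $\rho$ collapses at one point of a stratum, then it
collapses at all of its points.

\Step{Step 1: Binodal forms}
By Lemma~\ref{lem:group}(a), the kernel of $\rho$ contains an element
$\g=\diag(\z,\z^{-1},1,\dots,1)$ with $\z\ne1$. As an element of $\GLbar$,
$\g$ acts on the covering $\hat U/\ker\rho\to U$, and it fixes the fibre over
$F$ pointwise. The set $U^\g$ of $\g$-invariant smooth forms is connected. So
$\g$ fixes the fibre over every point of $U^\g$ pointwise. Hence a loop based
at a point of $U^\g$ and its translate by $\g$ have the same image under
$\rho$.

Let $f_1$ be the $\g$-invariant form given in the chart $x_n=1$ by
\[
  (x_0^d+x_1^d-d\,x_0x_1+d-2)+\sum_{i=2}^{n-1}q_i(x_i),
\]
where the $q_i$ are general monic polynomials of degree $d$ with a double
root. Its part of top degree is a Fermat form, so there are no singular points
at infinity. The polynomial in parentheses has only nondegenerate critical
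points, and those with critical value $0$ are the points $(\xi,\xi^{-1})$ with
$\xi\in\mu_d$. Thus $X_{f_1}$ has exactly $d$ singular points, all of them
nodes, and $\g$ fixes none of them.

Take a small $\g$-invariant ball $B$ about $f_1$ and a base point in
$B\cap U^\g$. The group $\pi_1(B\setminus\D)$ is free abelian on meridians
$m_p$ indexed by the nodes, and $\rho(m_p)=\rho(m_{\g p})$. Smoothing all the
nodes except $p$ and $\g p$ gives a binodal form at which $\rho$ collapses.

\Step{Step 2: Cuspidal forms}
Let $e_0,\dots,e_n\in\PP^n$ be the coordinate points. Let $f_2$ be a general
linear combination of all monomials of degree $d$ other than
\[
  x_0^{d-1}x_i,\qquad x_1^{d-1}x_i,\qquad x_1^{d-2}x_2x_i\qquad(0\le i\le n).
\]
The monomials that occur include $x_i^d$ for $i\ge2$. They also include
$x_0^2x_1^{d-2}$ if $d\ge4$, and $x_0x_1x_3$ if $d=3$, in which case $n\ge3$.
By Bertini's theorem, $X_{f_2}$ is smooth away from $e_0$ and $e_1$.

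At $e_0$ the quadratic part of $f_2$ is nondegenerate. At $e_1$ it is a
nondegenerate form in $x_0,x_3,\dots,x_n$, and the coefficient of $x_2^3$ is
nonzero. For $d\ge4$ this holds because the relevant squares occur. For $d=3$
one uses $x_0x_1x_3$ together with the squares of the remaining variables. So
$e_0$ is a node and $e_1$ is a cusp. The monomials $x_0^d$, $x_1^d$ and
$x_1^{d-1}x_2$ span the sum of the two Tjurina algebras.

The local fundamental group at $f_2$ is therefore $\ZZ\times B_3$, where $B_3$
is the braid group. It has a central meridian $m$, and $B_3$ is generated by
two conjugate meridians $m_1,m_2$. Collapse at nearby binodal forms gives
$\rho(m_1)=\rho(m)=\rho(m_2)$. Hence $\rho$ collapses at nearby cuspidal
forms.

\Step{Step 3: A plane section}
The forms in $\D$ that are not one-nodal, binodal or cuspidal have codimension
at least $3$ in $W$. Indeed, the $3$-jet of a form at a point is arbitrary, so
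a singularity that is neither a node nor a cusp occurs in codimension at least
$3$. The forms singular at two given points make up a linear space of
codimension $2n+2$, whose general member is binodal by Step~1, and the two
points depend on $2n$ parameters.

So a general plane $\PP^2\subset\PP W$ meets the discriminant in a curve $C$
with only nodes and cusps, and at each of them all local meridians have the
same image under $\rho$. By Zariski's theorem~\cite[Chapter~4]{Dimca},
$\pi_1(\PP^2\setminus C)$ surjects onto $\pi_1(\PP U)$.

Choose Milnor balls about the singular points of $C$, and let $C'$ be a smooth
curve of the same degree that is very close to $C$. Outside the balls the two
complements are homeomorphic. On the boundary of a ball, $\rho$ sends a loop
to $\rho(m)^k$, where $m$ is a local meridian and $k$ is the linking number of
the loop with the curve. The same formula defines a homomorphism on the
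fundamental group of the complement of $C'$ in the ball. By van Kampen's
theorem we obtain a homomorphism on $\pi_1(\PP^2\setminus C')$ with the same
image as $\rho$. Since $C'$ is smooth, this group is finite cyclic.
\end{proof}

\section{Self-Maps of Fixed Loci}\label{sec:fixed}

We call a self-map $(\Phi,\rho)$ of $\Mcal_d^n$ \emph{normalized} if
$\Phi(o)=o$ and $\rho$ is the identity on $G$. The derivative of a normalized
map commutes with $G$. Hence
\begin{equation}\label{eq:ca}
  d\Phi_o(x^a)=c_a\,x^a\qquad(a\in I),
\end{equation}
where the scalar $c_a$ is unchanged by permutations of the entries of $a$.

Let $K$ be a subgroup of $G$. Let $\Tcal(K)$ be the component through $o$ of
the fixed locus of $K$ in $\Tcal$. It is a submanifold whose tangent space at
$o$ is $T^K$. Let $\G(K)$ be the group of elements of $\G$ that centralize $K$
and preserve $\Tcal(K)$, and let $C(K)$ be the centralizer of $K$ in $\GLbar$.
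Then
\begin{equation}\label{eq:fixed}
  \Mcal(K):=[\Tcal(K)/\G(K)]=[U^K/C(K)].
\end{equation}
To see this, consider the orbifold of pairs consisting of a smooth
hypersurface $X$ and a homomorphism $\iota:K\to\Lin(X)$. Homomorphisms from a
finite group to $\GLbar$ are locally rigid up to conjugacy, and $U^K$ is
connected. So both quotients describe the connected component that contains
$X_F$ with the inclusion of $K$.

A normalized map acts on such pairs by
$(p,\iota)\mapsto(\Phi(p),\rho\circ\iota)$. It therefore preserves $\Tcal(K)$
and $\G(K)$, and it induces a self-map of $\Mcal(K)$. This self-map commutes
with the action of the normalizer of $K$ in $\GLbar$, because that action only
composes $\iota$ with automorphisms of $K$.

Each group $K$ below is generated by pseudo-reflections of $\CC^{n+1}$. Since
$n+1\ge3$, a pseudo-reflection is not conjugate to a nontrivial scalar
multiple of itself. So the elements of $C(K)$ are represented by matrices that
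commute with these generators.

We need two classical results. Let $d\ge5$.
\begin{itemize}
\item (Artin~\cite{Artin}.) A homomorphism $B_d\to S_d$ whose image is
transitive and not cyclic is the standard projection followed by an
automorphism of $S_d$.
\item (Kaliman, Lin; see~\cite{Kaliman}, \cite[\S12]{Lin}
and~\cite[Theorem~4.4]{ChenSalter}.) Every nonconstant holomorphic self-map of
$M_{0,d}$ is given by a permutation of the $d$ points.
\end{itemize}

\begin{proposition}\label{prop:fixed}
Let $(\Phi,\rho)$ be normalized.
\Part{a} If $d=3$, then $d\Phi_o$ is the identity.
\Part{b} If $d=4$, then $\Phi$ fixes $\Tcal(H)$ pointwise.
\Part{c} If $d\ge5$, then $\Phi$ acts on $\Tcal(H)$ as
$\tau=\diag(\varepsilon,1,\dots,1)\in A$ for some $\varepsilon=\pm1$.
\end{proposition}

\begin{proof}
We prove (a) and (b) together. Consider the pencil
\begin{align*}
  &x_0^3+x_1^3+x_2^3+s\,x_0x_1x_2 &&\text{if $d=3$},\\
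  &x_0^4+x_1^4+s\,x_0^2x_1^2 &&\text{if $d=4$}.
\end{align*}
The substitutions in these three or two variables that fix every form of the
pencil make up the irreducible reflection group $G(3,3,3)$ or $G(4,2,2)$. Its
invariants of degree $d$ are spanned by the pencil. Let $K\subset G$ be
generated by this group and by the $r_i$ for the remaining variables. By
Schur's lemma, the elements of $C(K)$ are diagonal, and scalar on the variables
of the pencil. So by~\eqref{eq:fixed}, the coarse space of $\Mcal(K)$ is the
curve $S=\PP^1\setminus P$ with coordinate $s$, where
\[
  P=\{s^3=-27\}\cup\{\infty\}\ \text{ if $d=3$},\qquad
  P=\{2,-2,\infty\}\ \text{ if $d=4$}.
\]
The function $s$ is a local coordinate on $\Tcal(K)$ at $o$, and $\Phi$
induces a holomorphic map $\psi:S\to S$.

Any substitution that preserves the pencil normalizes $K$, so $\psi$ commutes
with it. Two such substitutions are $r_0$ and the discrete Fourier transform
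in the variables of the pencil. The first fixes $\infty$ and permutes the
other points of $P$ cyclically. The second moves $\infty$. They therefore
generate a finite group of M\"obius transformations that acts on $P$ through a
group containing $A_4$ if $d=3$, and through $S_3$ if $d=4$. This group is not
cyclic, so it has no fixed point in $S$, and $\psi$ is not constant.

By Picard's theorem $\psi$ is a rational function with
$\psi^{-1}(P)\subset P$. If it has degree $k$, then the Riemann--Hurwitz
formula gives $\#P\ge k\,\#P-(2k-2)$, so $k=1$. The permutation of $P$ induced
by $\psi$ commutes with $A_4$ or $S_3$, so it is trivial. Thus $\psi$ is the
identity, and $\Phi$ fixes $\Tcal(K)$ pointwise.

If $d=3$, this gives $c_{(1,1,1,0,\dots,0)}=1$. Every element of $I$ is a
permutation of this one, which proves (a). If $d=4$, then $H\subset K$, and
both $\Tcal(K)$ and $\Tcal(H)$ are connected curves. So they are equal, which
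proves (b).

\Part{c} The set $U^H$ consists of the smooth forms
$g(x,y)+\sum_{i\ge2}c_ix_i^d$, and $C(H)$ is the image of
$\GL_2(\CC)\times(\CC^*)^{n-1}$. By~\eqref{eq:fixed},
\[
  \bigl[\Tcal(H)/(\G(H)/H)\bigr]=\Mcal_d^1=[M_{0,d}/S_d].
\]
The stabilizer of $o$ in $\G(H)/H$ is the dihedral group $D$ of order $2d$
that preserves the roots of $x^d+y^d$.

So $(\Phi,\rho)$ induces a self-map $(\Psi,\sigma)$ of $\Mcal_d^1$, where
$\Psi$ fixes a point over $o$ and $\sigma$ is the identity on its stabilizer
$D$. The fundamental group of $\Mcal_d^1$ is a quotient of $B_d$. Let $\pi$ be
its standard projection to $S_d$. The image of $\pi\circ\sigma$ contains
$\pi(D)$, which is transitive and not cyclic. By Artin's theorem,
$\pi\circ\sigma=\theta\circ\pi$ for an automorphism $\theta$ of $S_d$. Hence
$\Psi$ descends to a $\theta$-equivariant self-map of $M_{0,d}$. This map is
not constant, since $S_d$ does not embed in $\PGL_2(\CC)$ and so has no fixed
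point in $M_{0,d}$. By the theorem of Kaliman and Lin, it is a permutation.

It follows that $\Psi$ is a deck transformation. It fixes the base point, so
$\Phi$ acts on $\Tcal(H)$ as an element of $D$. The group $D$ acts faithfully
on $T^H$, which is spanned by the $x^jy^{d-j}$ with $2\le j\le d-2$, and
$\Phi$ commutes with $D$. So this element is central in $D$. The center of $D$
is trivial for odd $d$, and it is generated by $x\mapsto-x$ for even $d$.
\end{proof}

\section{The Derivative in the Normal Directions}

\begin{proposition}\label{prop:main}
If $(\Phi,\rho)$ is normalized, then $\Phi$ is the identity.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:hodge}(b), it suffices to show that all the scalars
$c_a$ in~\eqref{eq:ca} equal $1$. For $d=3$ this is
Proposition~\ref{prop:fixed}(a). So let $d\ge4$. Let $\tau$ and $\varepsilon$
be as in Proposition~\ref{prop:fixed}(c), with $\tau=1$ and $\varepsilon=1$ if
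$d=4$. Put
\[
  (\Phi',\rho')=(\tau\Phi,\tau\rho\tau^{-1}).
\]
Then $\Phi'$ fixes $\Tcal(H)$ pointwise, and $\rho'$ is the identity on $A$.

\Step{Step 1: The derivative is a function of $g$}
For $\g\in\G(H)$ put $\kappa(\g)=\g^{-1}\rho'(\g)$. This element centralizes
$H$ and fixes $\Tcal(H)$ pointwise. In particular it lies in $G$. We claim
that it lies in $H$. For $d\ge5$ this holds because $D$ acts faithfully on
$T^H$.

For $d=4$, the kernel of the action of $\G(H)$ on $\Tcal(H)$ is the group $K$
from the proof of Proposition~\ref{prop:fixed}(b). So $K$ is normal in
$\G(H)$. Since $\rho'=\rho$ is the identity on $K$, the elements $\g$ and
$\rho'(\g)$ induce the same automorphism of $K$. Hence $\kappa(\g)$ lies in
$K\cap C(K)=H$, and the claim follows. As $H$ is central in $\G(H)$, the map
$\kappa:\G(H)\to H$ is a homomorphism.

Identify $V_d^\circ$ with the set of forms $f_g$. Let $\hat V$ be the
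component through $\hat F$ of its preimage in $\hat U$. Then $\hat V$ maps
into $\Tcal(H)$, and its deck group $\Lambda$ is a quotient of
$\pi_1(V_d^\circ)$ contained in $\G(H)$.

The discriminant is irreducible, so its winding number gives an isomorphism
$H_1(V_d^\circ,\ZZ)\cong\ZZ$. The loop $t\mapsto e^{2\pi\sqrt{-1}\,t}x^d+y^d$
has class $d-1$. It is obtained by moving $F$ along a path in $\GLbar$ from
$1$ to $r_0$, so its image in $\Lambda$ is $r_0^{\pm1}$. Now $\kappa(r_0)=1$,
and $H$ is abelian of exponent $d$. Hence $\kappa$ is trivial on $\Lambda$.
That is, $\Phi'$ commutes with $\Lambda$.

A point of $\hat V$ over $g$ identifies $R(f_g)_d$ with the tangent space of
$\Tcal$ at a fixed point of $\Phi'$. So $d\Phi'$ gives an endomorphism of
$R(f_g)_d$, and we have just shown that it depends only on $g$. It commutes
with $H$, so it preserves each summand $V_jz^b$. For $2\le j\le d-2$ and
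$|b|=d-j$ we thus obtain a holomorphic map
\[
  E:V_d^\circ\longrightarrow\End(V_j),\qquad
  d\Phi'(hz^b)=\bigl(E(g)h\bigr)z^b .
\]
The connected group $\GL_2(\CC)$ preserves $\hat V$, and the map
$\hat V\to\Tcal$ is constant on its orbits. Therefore
\begin{equation}\label{eq:cov}
  E(g\circ u)(h\circ u)=\bigl(E(g)h\bigr)\circ u
  \qquad\text{for all $u\in\GL_2(\CC)$.}
\end{equation}

\Step{Step 2: The map $E$ is a constant scalar}
Let $g_\e$ be a disc as in Proposition~\ref{prop:growth}(b), so that
$|\Disc g_\e|$ is comparable to $|\e|$. Let $h\in V_j$ with $|h|\le1$. By
Proposition~\ref{prop:growth}(a), the map $t\mapsto f_{g_\e}+thz^b$ sends a
disc of radius $c|\e|^{j/d}$ into $U$. Lift it to $\hat U$, project it to
$\Tcal$, and compose with $\Phi'$. Proposition~\ref{prop:hodge}(a) gives
\[
  \bigl\|\bigl(E(g_\e)h\bigr)z^b\bigr\|\le C|\e|^{-j/d}.
\]
Combining this with Proposition~\ref{prop:growth}(b), we find that
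\[
  |E(g_\e)h|\le C|\e|^{-j/d}\bigl(\log(1/|\e|)\bigr)^k=o\bigl(|\e|^{-1}\bigr).
\]
The function $E(g_\e)$ is single-valued, so its singularity at $\e=0$ is
removable.

This holds for all such discs. Hence $E$ extends holomorphically across a
dense Zariski open subset of the discriminant, and by Hartogs' theorem it
extends to all of $V_d$. Taking $u$ scalar in~\eqref{eq:cov} shows that
$E(tg)=E(g)$ for $t\in\CC^*$. So $E$ is constant, equal to $E(0)$.
By~\eqref{eq:cov} this constant commutes with the irreducible action of
$\GL_2(\CC)$ on $V_j$, so it is a scalar.

\Step{Step 3: The eigenvalues}
The eigenvalue of $d\Phi'_o$ on $x^a$ is $\varepsilon^{a_0}c_a$. It equals $1$
on $T^H$, so
\begin{equation}\label{eq:two}
  c_{(j,d-j,0,\dots,0)}=\varepsilon^j\qquad(2\le j\le d-2).
\end{equation}
Step~2, applied at $g=x^d+y^d$, shows that
\begin{equation}\label{eq:merge}
  \varepsilon^{a_0}c_{(a_0,a_1,a_2,\dots,a_n)}=c_{(0,a_0+a_1,a_2,\dots,a_n)}
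  \quad\text{if $2\le a_0+a_1\le d-2$.}
\end{equation}
If $d\ge5$, take $a=(3,0,d-3,0,\dots,0)$ in~\eqref{eq:merge}. The two values
of $c$ that appear are equal by symmetry and nonzero by~\eqref{eq:two}. So
$\varepsilon=1$ in all cases.

We now prove that $c_a=1$ by induction on the number of nonzero entries of
$a\in I$. There are at least two. If there are exactly two,
use~\eqref{eq:two}. Otherwise permute the entries so that $a_0$ and $a_1$ are
the two smallest nonzero ones. Then
\[
  2\le a_0+a_1\le\lfloor 2d/3\rfloor\le d-2,
\]
and~\eqref{eq:merge} reduces the number of nonzero entries by one.
\end{proof}

\section{Proofs of Theorems~\ref{thm:self} and~\ref{thm:down} and of
Corollary~\ref{cor:coarse}}

\begin{proof}[Proof of Theorem~$\ref{thm:down}$]
Let $(\Phi,\rho)$ be nonconstant. By Proposition~\ref{prop:hodge}(c), the
group $\rho(\G)$ is infinite. By Proposition~\ref{prop:kill}, $\rho$ is
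injective on $G$. So $G$ embeds in the stabilizer of $\Phi(o)$, which is the
linear automorphism group of a smooth hypersurface of degree $d'$ in
$\PP^{n'}$. Apply Lemma~\ref{lem:group}(b).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:self}$]
Let $(\Phi,\rho)$ be a nonconstant self-map. As in the preceding proof,
Lemma~\ref{lem:group}(b) applies, and it shows that $\Phi(o)$ lies over the
Fermat point. After composing with an element of $\G$ we may assume that
$\Phi(o)=o$. Then $\rho$ restricts to an automorphism $\alpha$ of $G$. By the
same lemma $\alpha(A)$ is conjugate to $A$ in $G$, so $\alpha(A)=A$.

Let $k$ be the order of $\alpha$. The iterate $(\Phi^k,\rho^k)$ is normalized,
so $\Phi^k$ is the identity by Proposition~\ref{prop:main}. In particular
$L=d\Phi_o$ is invertible. It satisfies $L\g=\alpha(\g)L$ for $\g\in G$, so
$\alpha$ is inner by Lemma~\ref{lem:group}(c). After composing with an element
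of $G$, the pair $(\Phi,\rho)$ is itself normalized. By
Proposition~\ref{prop:main} again, $\Phi$ is the identity. Finally, $\G$ acts
faithfully on $\Tcal$ by Lemma~\ref{lem:group}(a), so $\rho$ is the identity
as well.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:coarse}$]
Let $\Sigma\subset\Tcal$ be the set of points with nontrivial stabilizer. By
Proposition~\ref{prop:codim} in the appendix, $\Sigma$ has codimension at
least $2$ and no stabilizer contains a pseudo-reflection. By the
Chevalley--Shephard--Todd theorem, the image of $\Sigma$ is exactly the
singular locus of $M_d^n=\Tcal/\G$. The manifold $\Tcal\setminus\Sigma$ is
simply connected, so it is the universal cover of the smooth locus.

An automorphism $\phi$ of $M_d^n$ therefore lifts to an automorphism $\Phi$ of
$\Tcal\setminus\Sigma$ that is equivariant for an automorphism of $\G$. Let
$p\in\Sigma$, and let $B$ be a small ball about $p$. The set $B\setminus\Sigma$
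is connected, so $\Phi$ maps it into one component of the preimage of a small
neighborhood of $\phi(\G p)$. We may take this component to be a coordinate
ball. By Riemann's extension theorem, $\Phi$ extends across $p$. We obtain a
nonconstant holomorphic self-map of $\Mcal_d^n$ that induces $\phi$, and
Theorem~\ref{thm:self} shows that $\phi$ is the identity.
\end{proof}

\appendix
\section{The Codimension of the Locus with Automorphisms}

\begin{proposition}\label{prop:codim}
Let $(n,d)$ be admissible with $(n,d)\ne(3,3)$, and let $f\in U$. The fixed
space in $R(f)_d$ of a nontrivial element of $\Lin(X_f)$ has codimension at
least $2$.
\end{proposition}

\begin{proof}
We may assume that the element has prime order $p$. Represent it by a diagonal
substitution $x_i\mapsto\lambda_ix_i$ that fixes $f$, with
$\lambda_0\ne\lambda_1$. Let $\nu$ be the number of monomials of degree $d$
that are not invariant, and let $e$ be the number of unordered pairs $\{i,j\}$
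with $\lambda_i\ne\lambda_j$. The exact sequence
\[
  0\longrightarrow\mathfrak{gl}_{n+1}\longrightarrow W
  \longrightarrow R(f)_d\longrightarrow0
\]
shows that the codimension is $\nu-2e$.

\Step{Case 1: $p\nmid d-1$}
The $\lambda_i$ lie in $\mu_{pd}$, which is permuted by
$\lambda\mapsto\lambda^{1-d}$. Let $m(\lambda)$ be the multiplicity of
$\lambda$. Among the $(n+1)^2$ monomials $x_i^{d-1}x_j$, the number of
invariant ones is
\[
  \sum_\lambda m(\lambda)\,m(\lambda^{1-d})\le\sum_\lambda m(\lambda)^2
  =(n+1)^2-2e .
\]
So it suffices to find two further monomials that are not invariant. If
$d\ge4$, there is one in each of the pairs
\[
  \{x_0^2x_1x_2^{d-3},\ x_0x_1^2x_2^{d-3}\},\qquad
  \{x_0^2x_2^{d-2},\ x_0x_1x_2^{d-2}\}.
\]
If $d=3$, then $n\ge4$, and there is one in each of the pairs
$\{x_0x_2x_3,\ x_1x_2x_3\}$ and $\{x_0x_2x_4,\ x_1x_2x_4\}$.

\Step{Case 2: $p\mid d-1$ and $d\ge4$}
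Since $p$ is prime to $d$, we may assume that all $\lambda_i$ lie in $\mu_p$.
If $\lambda_i\ne\lambda_j$, then exactly $(d-1)/p$ of the $d-1$ monomials
$x_i^kx_j^{d-k}$ with $0<k<d$ are invariant, so at least two are not. This
accounts for $2e$ monomials. One more comes from the first pair displayed in
Case~1. Another is $x_i^d$ for any $i$ with $\lambda_i\ne1$.

\Step{Case 3: $p=2$ and $d=3$}
We may assume that the eigenvalues are $1$ and $-1$, with multiplicities
$a,b\ge1$, where $a+b\ge5$. Then
\[
  \nu-2e=b\binom{a+1}{2}+\binom{b+2}{3}-2ab
  =\frac{ab(a-3)}{2}+\binom{b+2}{3}.
\]
This is at least $3$ if $a\ge4$, and at least $4$ if $a=3$. If $a\le2$, then
$b\ge3$ and it equals $\binom{b+2}{3}-b\ge7$.
\end{proof}

\end{document}
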